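\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem*{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\p}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title{Linearly Degenerate Systems of Hydrodynamic Type, Reciprocal Transformations and the Gradient Catastrophe}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We disprove Majda's conjecture that smooth solutions of a linearly degenerate system of conservation laws cannot break while they stay in a compact set of states. With the help of a reciprocal transformation we construct an explicit counterexample that has a strictly convex entropy. The conjecture also fails for Hamiltonian systems of hydrodynamic type, and for solutions of arbitrarily small amplitude.
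\end{abstract}

\section{Introduction}
We consider systems of hydrodynamic type written as conservation laws,
\begin{equation}\label{sys}
u_t+f(u)_x=0,\qquad u\in\Omega\subset\R^n .
\end{equation}
Such a system is \emph{hyperbolic} if the matrix $Df(u)$ is diagonalizable over $\R$, and \emph{strictly hyperbolic} if moreover its eigenvalues $\lambda_i(u)$, the \emph{speeds}, are distinct. A function $S(u)$ is an \emph{entropy} if $\nabla S\cdot df=dG$ for some function $G(u)$. The system is \emph{Hamiltonian} in the sense of Dubrovin and Novikov \cite{DN} if $f=\eta\nabla h$, where $\eta$ is a constant nondegenerate symmetric matrix.

A reciprocal transformation replaces $x$ and $t$ by the potentials of two conservation laws. Xue and Zhang \cite{XZ} proved that linear reciprocal transformations preserve bihamiltonian structures of hydrodynamic type. In the semisimple case, Liu, Wang and Zhang \cite{LWZ} extended this to dispersive deformations. Another property preserved by reciprocal transformations concerns the breaking of solutions. A hyperbolic system with smooth speeds is called (totally) \emph{linearly degenerate} if
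\[
r\cdot\nabla\lambda_i=0\quad\text{for all } r\in\ker(Df-\lambda_i),\qquad i=1,\dots,n .
\]

For a semisimple bihamiltonian system the meaning of this condition is easy to see. In real canonical coordinates the system reads $R^i_t+\lambda_iR^i_x=0$, and the Lam\'e coefficients $H_i$ of either metric satisfy $\p_j\lambda_i=(\lambda_j-\lambda_i)\p_j\log H_i$ for $j\ne i$, see \cite{Ts}. Hence
\[
(\p_t+\lambda_i\p_x)\frac{R^i_x}{H_i}=-\p_i\lambda_i\,\frac{(R^i_x)^2}{H_i}.
\]
Linear degeneracy makes the right hand side vanish. The gradient then stays bounded as long as the solution stays in a compact part of the coordinate domain. For two-component systems this fact is due to Rozhdestvenskii and Sidorenko \cite{RS}. It extends to conservation laws with a full set of Riemann invariants \cite{Se}, and such linearly degenerate systems can be integrated explicitly \cite{Fe}.

It has long been expected that Riemann invariants are not needed for this conclusion. In one space dimension, the assertion of Majda \cite[Chap.~3]{Ma} that linearly degenerate systems never form shocks from smooth data takes the following form.

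\begin{conjecture}
A smooth solution of a linearly degenerate hyperbolic system \eqref{sys}, constant for large $|x|$, remains smooth as long as its values stay in a compact subset of $\Omega$.
\end{conjecture}

The compactness condition cannot be dropped \cite{NS}. In support of the conjecture, strictly hyperbolic linearly degenerate systems have global smooth solutions for data of small total variation \cite{Br}, see also \cite{LZK}, whereas genuinely nonlinear systems break \cite{Jo}. On the other hand, wave interactions in systems of three or more equations can amplify the variation or the amplitude without bound \cite{JMR,Yo}, and can make discontinuous solutions blow up in finite time \cite{Je}. We know of no earlier counterexample to the conjecture.

In this paper we show that the conjecture is false. It stays false under each of three natural extra hypotheses: a strictly convex entropy, a Hamiltonian structure, or small amplitude. In the first two cases we start from an auxiliary system with an elementary solution that becomes unbounded, and so does not contradict the conjecture. That solution is bounded in a cone with vertex at the singular point. A reciprocal transformation opens the cone into a half-plane, and only the blow-up of the gradient is left.

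The results are stated in Sec.\,\ref{sec-2} and proved in Sec.\,\ref{sec-3}. Sec.\,\ref{sec-4} contains two examples, one of which has only three components, and Sec.\,\ref{sec-5} lists some remaining questions.

\section{The main results}\label{sec-2}
Let $u$ be a $C^\infty$ solution of \eqref{sys} on a strip $\R\times[t_0,0)$ that is constant for large $|x|$. We say that $u$ has a \emph{gradient catastrophe in $\Omega$} if its values lie in a compact subset of $\Omega$ and
\[
\sup_x|u_x(x,t)|\to\infty\quad\text{as } t\uparrow0 .
\]

We identify $\C$ with $\R^2$, write $\la z,w\ra=\re(z\bar w)$, and put
\[
\gamma=e^{5\pi i/6},\qquad \kappa=\frac{3\sqrt3}{16}.
\]
Our main example lives on the convex domain
\[
\Omega=\{u=(P,Q,R)\in\C\times\C\times\R:\ |P|^2+\kappa^2R^2<1\}\subset\R^5 .
\]
For $u\in\Omega$ let $v=(p,q,\rho)\in\C\times\C\times\R$ be the solution of the linear system
\begin{equation}\label{uv}
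P=p+\kappa Rq,\qquad Q=q+\kappa Rp+\gamma P\rho,\qquad R=\rho+\la\gamma P,q\ra ,
\end{equation}
whose matrix will be seen to be positive definite. Define the rational functions
\begin{equation}\label{flux}
f(u)=\frac{\bigl(q,\ p+\gamma\rho q,\ \la\gamma q,q\ra\bigr)}{1+\frac9{32}|q|^2},\qquad S(u)=\frac12\,u\cdot v .
\end{equation}

\begin{theorem}\label{th-1}
The system \eqref{sys} with the flux \eqref{flux} has the following properties.
\begin{enumerate}
\item[(i)] $S$ is an entropy, and its Hessian is positive definite on $\Omega$.
\item[(ii)] The system is hyperbolic and linearly degenerate on $\Omega$. It is strictly hyperbolic on $\Omega'=\{u\in\Omega:\ q\ne\pm p\}$.
\item[(iii)] It has a solution with a gradient catastrophe in $\Omega'$. For $|x|\le1$ this solution is given by
\begin{equation}\label{sol}
p=\sqrt{2/3}\;s^{-i\omega},\quad q=-i\omega\xi p,\quad \rho=\omega\xi,\quad \kappa R=\frac{2\xi}{16+\xi^2},
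\end{equation}
where $\omega=1/\sqrt3$, $s=\frac12\bigl(\sqrt{t^2+x^2/4}-t\bigr)$ and $\xi=x/s$.
\end{enumerate}
\end{theorem}

In particular $\kappa R_x(0,t)=1/(8|t|)$. As we saw above, a semisimple bihamiltonian structure rules out such behaviour. A single Hamiltonian structure does not.

\begin{theorem}\label{th-2}
There is a real analytic Hamiltonian system of hydrodynamic type on a domain in $\R^{10}$ that is hyperbolic with speeds of constant multiplicity two, is linearly degenerate, and has a solution with a gradient catastrophe in this domain.
\end{theorem}

The solutions in these two theorems oscillate with a fixed amplitude. The next result shows that the conjecture also fails in every neighbourhood of a constant state.

\begin{theorem}\label{th-3}
There is a $C^\infty$ map $f:\R^5\to\R^5$ such that $Df(u)$ has the eigenvalues $-2,-1,0,1,2$ for all $u$, and such that the following holds. For every $\ve>0$ the system \eqref{sys} has a solution with a gradient catastrophe that is compactly supported in $x$ and satisfies $|u|\le\ve$. This solution extends continuously to $t=0$, and its total variation tends to infinity as $t\uparrow0$.
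\end{theorem}

\begin{remark}
After a dilation of $(x,t)$, the initial data in Theorem \ref{th-3} are as small as we wish in any given $C^k$ norm. So in the global existence theorem of \cite{Br}, smallness of the total variation cannot be replaced by smallness in these norms.
\end{remark}

\section{Proof of the main results}\label{sec-3}
We begin with two lemmas. Denote by $\mathcal H$ the half-plane $t\le0$ with the origin removed. On an auxiliary half-plane with coordinates $(x,\tau)$, $\tau<0$, put $s=-\tau$ and $\xi=x/s$. For a constant $M>0$ define
\begin{equation}\label{rec}
t=\tau+\frac{x^2}{M^2s},\qquad dt=a\,dx+b\,d\tau,\qquad a=\frac{2\xi}{M^2},\quad b=1+\frac{\xi^2}{M^2}.
\end{equation}

\begin{lemma}\label{lm-1}
The map $(x,\tau)\mapsto(x,t)$ is an analytic diffeomorphism onto its image, and it takes the cone $|\xi|\le M$ onto $\mathcal H$. If vector functions $u^0,f^0$ of $(x,\tau)$ satisfy $u^0_\tau+f^0_x=0$, then
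\begin{equation}\label{tr}
u=u^0+\frac ab f^0,\qquad f=\frac1b f^0
\end{equation}
satisfy $u_t+f_x=0$ in the coordinates $(x,t)$.
\end{lemma}
\begin{proof}
The inverse map is given by $s=\frac12(\sqrt{t^2+4x^2/M^2}-t)$ on the complement of the half-line $x=0$, $t\ge0$. The inequality $t\le 0$ is equivalent to $|\xi|\le M$. Finally, the form $u\,dx-f\,dt$ equals $u^0dx-f^0d\tau$, which is closed.
\end{proof}

In both applications of the lemma we use, with real constants $A,\omega$, the functions $p=As^{-i\omega}$ and $q=-i\omega\xi p$. In the coordinates $(x,\tau)$ they satisfy
\begin{equation}\label{rules}
\xi_\tau=\frac\xi s,\quad \xi_x=\frac1s,\quad p_x=0,\quad p_\tau+q_x=0,\quad q_\tau=-i\omega(1+i\omega)\frac{\xi p}{s}.
\end{equation}

\begin{lemma}\label{lm-2}
Let \eqref{sys} be strictly hyperbolic on $\Omega$, and let $u$ be a smooth solution on $\mathcal H$ with values in a compact set $K\subset\Omega$. For small $\delta>0$ there is a smooth solution on $\R\times[-\delta,0)$ that equals $u$ for $|x|\le1$, is constant for large $|x|$, and takes values in a compact subset of $\Omega$.
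\end{lemma}
\begin{proof}
Choose a smooth curve $(X(x),T(x))$ that equals $(x,0)$ for $|x|\le2$, equals $(0,-1)$ for $|x|\ge3$, and lies in $\mathcal H$ for $x\neq0$. At the time $-\delta$, $0<\delta\le1$, take the data $u(X(x),T(x)-\delta)$. They are smooth and take values in $K$, and on $|x|\ge\frac12$ they are bounded in $C^1$ uniformly in $\delta$.

Let $K'\subset\Omega$ be a compact neighbourhood of $K$, and let $c$ bound the absolute values of the speeds on $K'$. The local existence theorem gives a smooth solution with values in $K'$ on
\[
|x|\ge\tfrac12+c(t+\delta),\qquad 0\le t+\delta\le\delta_1,
\]
where $\delta_1>0$ does not depend on $\delta$. Take $\delta<\min(\delta_1,1/(2c))$. By finite speed of propagation, for $t<0$ this solution equals $u$ on $1\le|x|\le\frac32$ and is constant on $|x|\ge4$. We continue it by $u$ to $|x|\le1$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{th-1}]
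For any $u=(P,Q,R)\in\R^5$ define symmetric operators on $\R^5$ by
\[
C(u)(p,q,\rho)=\bigl(\kappa Rq,\ \kappa Rp+\gamma P\rho,\ \la\gamma P,q\ra\bigr),\qquad B_0(p,q,\rho)=(q,p,0).
\]
The operator $C(u)$ is linear in $u$, and its quadratic form is $2\la\kappa Rp+\gamma P\rho,q\ra$. By the Cauchy inequality its norm is at most $(\kappa^2R^2+|P|^2)^{1/2}$. Hence $E=I+C(u)$ is positive definite on $\Omega$.

Write $f=(f_P,f_Q,f_R)$. Since $\re\gamma=-\sqrt3/2$, the denominator in \eqref{flux} equals $b:=1-\kappa\la\gamma q,q\ra$, and therefore $1+\kappa f_R=1/b$. It follows that \eqref{uv} and \eqref{flux} give
\begin{equation}\label{EB}
u=Ev,\quad f=Bv,\qquad\text{where } E=I+C(u),\quad B=B_0+C(f).
\end{equation}

Consider the operator $Wy=y-C(y)v$. If $Wy=0$, then $y_P=\kappa y_Rq$ and $y_R=\la\gamma y_P,q\ra$. So $by_R=0$, whence $y_R=y_P=0$, $C(y)=0$ and $y=0$. Thus $W$ is invertible. Differentiating \eqref{EB} we get
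\begin{equation}\label{W}
W\,du=E\,dv,\qquad W\,df=B\,dv,\qquad Df=W^{-1}BE^{-1}W .
\end{equation}

(i) We have $S=\frac12v\cdot Ev$. Put $G=\frac12v\cdot Bv$. By \eqref{W},
\[
dS=v\cdot du-\tfrac12\,v\cdot C(du)v,\qquad dG=v\cdot df-\tfrac12\,v\cdot C(df)v ,
\]
so $S$ is an entropy. Differentiate $S$ twice along a straight line with direction $y\ne0$. Since $Ev'=Wy\neq0$, we obtain
\[
S''=v'\cdot\bigl(y-C(y)v\bigr)=v'\cdot Ev'>0 .
\]

(ii) The operator $B$ is symmetric and $E$ is positive definite. So by \eqref{W} the system is hyperbolic, and its speeds are the roots of $\det(B-\lambda E)$. Put
\[
j=1+\kappa(f_R-\lambda R)=\frac1b-\lambda\kappa R,\qquad z=f_P-\lambda P=jq-\lambda p .
\]
Then $B-\lambda E$ acts by
\[
(\dot p,\dot q,\dot\rho)\mapsto\bigl(j\dot q-\lambda\dot p,\ \ j\dot p-\lambda\dot q+\gamma z\dot\rho,\ \ \la\gamma z,\dot q\ra-\lambda\dot\rho\bigr).
\]
Splitting $\dot p$ and $\dot q$ into components parallel and orthogonal to $\gamma z$, we find
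\begin{equation}\label{char}
\det(B-\lambda E)=-\lambda(\lambda-j)(\lambda+j)\,\Pi(\lambda),\qquad \Pi(\lambda)=\lambda^2-j^2-|z|^2 .
\end{equation}
The linear factors have the roots $0$ and $\pm1/(b(1\pm\kappa R))$. The quadratic polynomial $\Pi$ has leading coefficient $1-\kappa^2R^2-|P|^2>0$, and $\Pi(0)<0$. So it has two simple nonzero roots, and all five speeds are analytic on $\Omega$. At the root of $\lambda\mp j$ we have $j\ne0$ and $\Pi=-j^2|q\mp p|^2$. Hence the speeds are distinct on $\Omega'$.

Each speed is a simple root of one of the four factors in \eqref{char}, and each factor has the form $Z(\lambda,f-\lambda u)$ with a fixed polynomial $Z$. Along an eigenvector we have $df-\lambda\,du=0$. Differentiating $Z=0$ in this direction therefore gives
\[
\frac{d}{d\lambda}\b[Z(\lambda,f-\lambda u)]\;d\lambda=0,
\]
so $d\lambda=0$. This is linear degeneracy.

(iii) Take $M=4$ in \eqref{rec}, and define $p,q,\rho$ as functions of $(x,\tau)$ by \eqref{sol}. Put
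\[
u^0=\bigl(p,\ q+\gamma\rho p,\ \rho+\la\gamma p,q\ra\bigr),\qquad f^0=\bigl(q,\ p+\gamma\rho q,\ \la\gamma q,q\ra\bigr).
\]
We check that $u^0_\tau+f^0_x=0$. The first equation is contained in \eqref{rules}. Given the first, the left hand side of the second is
\[
q_\tau+p_x+\gamma(p\rho_\tau+q\rho_x)=\frac{\omega\xi p}{s}\bigl(\gamma(1-i\omega)-i(1+i\omega)\bigr),
\]
which vanishes because $1\pm i\omega=\frac2{\sqrt3}e^{\pm\pi i/6}$. Next, $\re(i\gamma)=-\frac12$ and $|q|^2=\frac29\xi^2$ give
\begin{equation}\label{ab}
\kappa\bigl(\rho+\la\gamma p,q\ra\bigr)=\frac\xi8=a,\qquad 1-\kappa\la\gamma q,q\ra=1+\frac{\xi^2}{16}=b .
\end{equation}
So the two meanings of $b$ agree, and the third equation is the identity $a_\tau=b_x$.

Now define $u=(P,Q,R)$ and $f$ by \eqref{tr}. From \eqref{ab} we get
\[
\kappa R=a+\frac ab(1-b)=\frac ab=\frac{2\xi}{16+\xi^2}.
\]
Thus $u=u^0+\kappa Rf^0$, which is exactly \eqref{uv}, and $f=f^0/b$ is the flux \eqref{flux}. For $|\xi|\le4$ we have $|\kappa R|\le\frac14$ and $0\le\kappa R\xi\le1$. Since $P=(1-i\omega\kappa R\xi)p$, this gives
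\[
|P|^2+\kappa^2R^2\le\frac89+\frac1{16}<1 .
\]
Moreover $|q\mp p|\ge|p|=\sqrt{2/3}$. As $u$ is a continuous function of $\xi\in[-4,4]$ and of the point $p$ of a circle, it takes values in a compact subset of $\Omega'$.

By Lemma \ref{lm-1}, $u$ is a smooth solution on $\mathcal H$, and $\kappa R_x(0,t)=1/(8|t|)$. Lemma \ref{lm-2}, applied on $\Omega'$, completes the proof.
\end{proof}

For Theorem \ref{th-2} we use systems with the following property:
\begin{equation}\label{L}
Df(u)\,r=\lambda r\quad\Longrightarrow\quad f(u+\sigma r)=f(u)+\sigma\lambda r\ \text{ for small }\sigma .
\end{equation}
A strictly hyperbolic system with this property is linearly degenerate, and $D^2f(r,r)=0$ for its eigenvectors. Agafonov and Ferapontov \cite{AF} showed that linear congruences of lines give such systems, and that this class is invariant under reciprocal transformations; see also \cite{FPV}. We include the short arguments that we need.

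\begin{lemma}\label{lm-3}
Let the flux $f^0(u^0)$ be strictly hyperbolic with speeds $\lambda_i$ and satisfy \eqref{L}. Let $\ell$ be a linear form, and put $a=\ell(u^0)$, $b=1-\ell(f^0)$. Near any point where $b>0$ and all $b+\lambda_ia>0$, the formulae \eqref{tr} define a diffeomorphism $u^0\mapsto u$ and a strictly hyperbolic flux $f(u)$ that satisfies \eqref{L}.
\end{lemma}
\begin{proof}
The operator $Jy=y+\ell(y)f^0/b$ has determinant $1/b$. Differentiate along the line $u^0+\sigma r$, where $r$ is an eigenvector with speed $\lambda$. Then $(f^0)'=\lambda r$ and $b'=-\lambda a'$, so
\[
u'=\frac{b+\lambda a}{b}\,Jr,\qquad f'=\frac\lambda b\,Jr .
\]
Hence $u^0\mapsto u$ is a local diffeomorphism, and the new speeds are the distinct numbers $\lambda_i/(b+\lambda_ia)$. Along the line, $b+\lambda a$ is constant and $(Jr)'=\ell(r)f'$ is proportional to $Jr$. So $u$ moves on a straight line on which the new speed is constant, and \eqref{L} follows.
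\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{th-2}]
Put $\omega=1/\sqrt2$ and $\beta=\ve+i\omega(1-3\ve)$, where $\ve>0$ will be small. For $u^0=(p,q,\rho)\in\C\times\C\times\R$ define $f^0=(f_1,f_2,f_3)$ by
\begin{equation}\label{cong}
f_1=q,\qquad f_2=p+\rho f_1-pf_3,\qquad f_3=\re\bigl(\beta(1+q\bar f_1-\bar pf_2)\bigr).
\end{equation}
This linear system for $f^0$ has a unique solution when $\ve|p|^2<1$. Its quadratic terms are bilinear and skew-symmetric in the pair $(u^0,f^0)$, so they vanish on every pair $(r,\lambda r)$. Consequently, if $(r,\lambda r)$ is tangent to the graph of $f^0$, then the line in this direction lies on the graph. This proves \eqref{L}.

The functions
\begin{equation}\label{sol2}
p=s^{-i\omega},\qquad q=-i\omega\xi p,\qquad \rho=-\xi/2
\end{equation}
have the flux $f_1=q$, $f_2=(1+i\omega\xi^2/2-\xi^2/4)p$, $f_3=\xi^2/4$. Indeed, the first two relations in \eqref{cong} are immediate, and the third reduces to $\re(\beta(\frac34-\frac{i\omega}2))=\frac14$. By \eqref{rules} and $\omega^2=\frac12$, we have $u^0_\tau+f^0_x=0$. Take $M=\frac32$, and let $K_0$ be the compact set of states \eqref{sol2} with $|\xi|\le M$.

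We claim that on $K_0$ the speeds are real and distinct and lie in $(-M,M)$. Put
\[
z=q-\lambda p,\qquad D(\lambda)=\lambda^2-\lambda\rho+f_3-1 .
\]
Then $\lambda q-f_2=Dp+(\lambda-\rho)z$. Differentiating \eqref{cong}, we see that $(\dot p,\dot q,\dot\rho)$ is an eigenvector with the real speed $\lambda$ exactly when it is nonzero and
\[
\dot q=\lambda\dot p,\qquad D\dot p=z\dot\rho,\qquad
\lambda\dot\rho=\re\Bigl(\beta\bigl[\lambda\bar z\dot p+(Dp+(\lambda-\rho)z)\overline{\dot p}\,\bigr]\Bigr).
\]
If $D(\lambda)=0$, take $\dot\rho=0$. One real linear condition on $\dot p\in\C$ remains, so $\lambda$ is a speed. If $D(\lambda)\ne0$, take $\dot p=z$ and $\dot\rho=D$. Then $\lambda$ is a speed provided that it is a root of the cubic
\[
\Gamma(\lambda)=D(\lambda)\bigl(\lambda-\re(\beta\bar zp)\bigr)-\ve(2\lambda-\rho)|z|^2 .
\]

On $K_0$ we have $D=\lambda^2+\lambda\xi/2+\xi^2/4-1$, so
\[
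D(-\xi/2)=\xi^2/4-1<0,\qquad D(\pm M)=(\xi/2\pm3/4)^2+11/16>0 .
\]
Thus $D$ has two simple roots in $(-M,M)$, separated by $-\xi/2$. For $\ve=0$ we have $\Gamma=(\lambda+\xi/2)D$. By compactness, $\Gamma$ has three simple roots in $(-M,M)$ on all of $K_0$ when $\ve$ is small. At a root of $D$,
\[
\Gamma=-\ve D'(\lambda)(\lambda^2+\xi^2/2)\ne0 ,
\]
since $\lambda=0$ is not a root of $D$ when $\xi=0$. So $D$ and $\Gamma$ have no common root, and the claim is proved.

Let $\ell(u^0)=-4\rho/M^2$. On $K_0$ the functions $a,b$ of Lemma \ref{lm-3} are those of \eqref{rec}. They satisfy $b>0$ and $b\ge M|a|$, so $b+\lambda_ia>0$.

The map $u^0\mapsto u$ is injective on $K_0$. Indeed, $\ell(u)=a/b=2\xi/(M^2+\xi^2)$ determines $\xi\in[-M,M]$, and then the first component $(1-i\omega\xi a/b)p$ of $u$ determines $p$. A local diffeomorphism that is injective on a compact set is injective near it. So we obtain an analytic, strictly hyperbolic flux $f(u)$ with the property \eqref{L} on a domain $\Omega_1\subset\R^5$ containing the image of $K_0$. Lemmas \ref{lm-1} and \ref{lm-2} give a solution $u$ with a gradient catastrophe in $\Omega_1$, because $\ell(u)_x=2/(M^2|t|)$ at $x=0$.

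On $\Omega_1\times\R^5$ consider the Hamiltonian system
\[
u_t+\p_x\frac{\p h}{\p w}=0,\qquad w_t+\p_x\frac{\p h}{\p u}=0,\qquad h(u,w)=w\cdot f(u).
\]
It has the solution $(u,0)$, and its Jacobian matrix is
\[
\begin{pmatrix}Df&0\\ N&(Df)^T\end{pmatrix},\qquad N=w\cdot D^2f .
\]
Let $r_i,l_i$ be right and left eigenvectors of $Df$. One eigenvector with speed $\lambda_i$ is $(0,l_i)$. Another is $(r_i,y)$, where $((Df)^T-\lambda_i)y=-Nr_i$. This equation is solvable since $r_i\cdot Nr_i=0$ by \eqref{L}. So the system is hyperbolic with speeds of multiplicity two. It is linearly degenerate because $\lambda_i$ does not depend on $w$ and $r_i\cdot\nabla\lambda_i=0$.
\end{proof}

The last proof uses three-wave resonance, as in \cite{JMR}, repeated on shorter and shorter time intervals. Two components serve as local coordinates. The other three take turns, each receiving a wave of higher frequency from the remaining two. The idea of fitting a nonlinearity to a prescribed singular solution was used for wave equations by Tao \cite{Tao}.

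\begin{proof}[\bf Proof of Theorem \ref{th-3}]
\emph{Step 1: phases and cutoffs.} For $k\ge0$ put
\[
d_k=100^{-k},\qquad N_k=2^{k^2},\qquad \ve_k=2^{-k},\qquad I_k=[-2d_k,-d_k].
\]
Note that $N_kd_{k+1}\ge2\pi$ for $k\ge8$. Let $\mu_k\in\{-1,0,1\}$ be congruent to $k$ modulo $3$, and put $y_k=x-\mu_kt$ and $L_k=\p_t+\mu_k\p_x$. Then $y_k=\alpha_ky_{k-1}+\beta_ky_{k-2}$ with $\alpha_k,\beta_k\in\{\frac12,2,-1\}$. For $k\ge2$ the numbers
\[
m_k=\alpha_kN_k/N_{k-1},\qquad n_k=\beta_kN_k/N_{k-2}
\]
are nonzero integers of absolute value at most $16^k$. Starting from $\theta_0=N_0y_0$ and $\theta_1=N_1y_1$, define
\[
\theta_k=m_k\theta_{k-1}+n_k\theta_{k-2}-\pi/2,\qquad \psi_k=m_k\theta_{k-1}-n_k\theta_{k-2}.
\]
Then $\theta_k=N_ky_k+\mathrm{const}$, $|\p_x\psi_k|\le3N_k$, and
\begin{equation}\label{res}
2\cos(m_k\theta_{k-1})\cos(n_k\theta_{k-2})=\cos\psi_k-\sin\theta_k .
\end{equation}
The constant $\nu_k=|L_k\psi_k|=2N_k|\alpha_k(\mu_k-\mu_{k-1})|$ is at least $N_k$.

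Fix a smooth function $\chi\ge0$ with integral $1$ and support in $(-2,-\frac32)$. For $k\ge8$ put
\[
\chi_k(t)=\frac1{2d_k}\Bigl[\chi\Bigl(\frac t{d_k}\Bigr)+\chi\Bigl(\frac{t-\pi/\nu_k}{d_k}\Bigr)\Bigr].
\]
This function is supported inside $I_k$, and for every constant $c$
\begin{equation}\label{chi}
\int\chi_k\,dt=1,\qquad \int\chi_k\cos(\nu_kt+c)\,dt=0 .
\end{equation}
Choose smooth functions $\sigma_k(y)=\sigma_0(y/d_k)$ with values in $[0,1]$ such that
\[
\sigma_k=1\ \text{ for }\ \tfrac12d_{k+2}\le|y|\le5d_{k+1},\qquad
\operatorname{supp}\sigma_k\subset\{\tfrac14d_{k+2}\le|y|\le6d_{k+1}\}.
\]
The product $\chi_k(t)\sigma_k(y_k)$ is supported in $\mathcal D_k=\{t\in I_k,\ |y_k|\le6d_{k+1}\}$, and $|x|<2|t|$ on this set. On $\mathcal D_k$ we have $\frac12d_k<|y_j|<5d_k$ whenever $\mu_j\ne\mu_k$. Therefore, near $\mathcal D_k$,
\begin{equation}\label{plat}
\sigma_{k-1}(y_{k-1})=\sigma_{k-2}(y_{k-2})=1,\qquad \sigma_j(y_j)=0\ \text{ if } j\le k-4,\ \mu_j\neq\mu_k .
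\end{equation}

For each integer $m\ne0$ there is a function $\mathcal T_m\in C_c^\infty(\R)$ with
\[
\mathcal T_m(\cos\theta)=\cos m\theta,\qquad |\mathcal T_m^{(l)}|\le c_l\,m^{2l},
\]
where the constants $c_l$ do not depend on $m$. Indeed, the Chebyshev polynomial of degree $|m|$ is bounded by $\cosh\sqrt2$ on $[-1-m^{-2},1+m^{-2}]$, and Markov's inequality bounds its derivatives there. We multiply it by a cutoff supported in this interval and equal to $1$ on $[-1,1]$.

\emph{Step 2: the flux.} Number the components of $u$ as $u_{-2},\dots,u_2$, and put $X=(u_{-2}+u_2)/2$ and $T=(u_{-2}-u_2)/4$. For $k\ge8$ define
\begin{gather*}
F_k(u)=\frac{2\ve_k}{N_k}\,\chi_k(T)\,\sigma_k(X-\mu_kT)\,
\mathcal T_{m_k}\Bigl(\frac{u_{\mu_{k-1}}}{\ve_{k-1}}\Bigr)\mathcal T_{n_k}\Bigl(\frac{u_{\mu_{k-2}}}{\ve_{k-2}}\Bigr),\\
f_j(u)=j\,u_j+\sum_{k\ge8,\ \mu_k=j}F_k(u),\qquad -2\le j\le2 .
\end{gather*}
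For each $l$ there is a constant $C_l$ with $\|F_k\|_{C^l}\le C_l^{\,k}2^{-k^2}$. So the series converges with all its derivatives, and $f$ is smooth.

The intervals $I_k$ are disjoint, and $F_k$ does not depend on $u_{\mu_k}$. Hence at every point $Df-\operatorname{diag}(-2,\dots,2)$ has at most one nonzero row, and the diagonal entry of this row is zero. The eigenvalues of $Df$ are therefore $-2,\dots,2$.

\emph{Step 3: the solution.} For $k\ge8$ let $\Phi_k$ vanish for $t\le-2d_k$ and satisfy
\[
L_k\Phi_k=\frac{\ve_k}{N_k}\,\chi_k(t)\,\sigma_k(y_k)\,(\sin\theta_k-\cos\psi_k),
\]
and put $w_k=\p_x\Phi_k$. Integrating along the lines $y_k=\mathrm{const}$ and using \eqref{chi}, we find
\begin{equation}\label{out}
\Phi_k=\frac{\ve_k}{N_k}\,\sigma_k(y_k)\sin\theta_k\quad\text{for } t\ge-d_k .
\end{equation}
The same integration shows that $|w_k|\le C\ve_k$ everywhere, with $C$ independent of $k$.

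Fix $K\ge10$. Take $\zeta\in C_c^\infty(\R)$ with $y\zeta(y)\ge0$, $|\zeta|\le9d_K$, and $\zeta(y)=y$ for $|y|\le8d_K$. On the strip $-2d_K\le t<0$ define
\[
u_{\pm2}=\zeta(x\mp2t),\qquad u_j=\sum_{k\ge K-2,\ \mu_k=j}w_k\quad (j=-1,0,1).
\]
The sums are locally finite, so $u$ is smooth. The equations for $u_{\pm2}$ clearly hold. The other three follow by differentiation in $x$ once we show that, on the strip,
\begin{equation}\label{goal}
F_k(u(x,t))=-L_k\Phi_k\qquad\text{for all } k\ge8 .
\end{equation}
(For $k<K$ the right hand side vanishes there.)

If $F_k(u)\ne0$, then $(X,T)\in\mathcal D_k$, so $u_2>0>u_{-2}$. This forces $|x|<2|t|$, and then $(X,T)=(x,t)$ by the choice of $\zeta$. Thus both sides of \eqref{goal} vanish unless $k\ge K$ and $(x,t)\in\mathcal D_k$. At such a point again $(X,T)=(x,t)$, and $w_j=0$ for $j>k$. By \eqref{plat} and \eqref{out},
\[
u_{\mu_{k-1}}=\ve_{k-1}\cos\theta_{k-1},\qquad u_{\mu_{k-2}}=\ve_{k-2}\cos\theta_{k-2}.
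\]
Now \eqref{goal} is the identity \eqref{res}.

The solution is compactly supported in $x$, and it is bounded by a constant multiple of $2^{-K}$, which is arbitrarily small. The series converge uniformly, so $u$ extends continuously to $t=0$.

Finally, the supports of $\sigma_k,\sigma_{k\pm3},\sigma_{k\pm6},\dots$ are disjoint. So for $k\ge K$ and $-d_k\le t<0$ we have $u_{\mu_k}=\ve_k\cos\theta_k$ on the interval $d_{k+1}\le y_k\le5d_{k+1}$. At these times $\sup_x|u_x|\ge\ve_kN_k$, and the total variation is at least $\ve_kN_kd_{k+1}$. Both bounds tend to infinity with $k$.
\end{proof}

\section{Two examples}\label{sec-4}
The first example describes the singularity of Theorem \ref{th-1}. The second shows that the conjecture fails as soon as Riemann invariants need not exist, that is, for $n=3$.

\begin{example}
At $t=0$ the solution \eqref{sol} has $s=|x|/4$ and $\xi=\pm4$, so
\[
P(x,0)=\sqrt{2/3}\,(1-i\omega)\,(|x|/4)^{-i\omega},\qquad \kappa R(x,0)=\tfrac14\operatorname{sign}x .
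\]
Thus $R$ has developed a jump, while $P$ winds infinitely often around a circle on each side of it.

Characteristics of one family also focus, as they do when a shock forms. In the coordinates $(x,\tau)$, a characteristic with speed $\lambda$ has the slope $dx/d\tau=\Lambda$, where $\lambda=\Lambda/(b+a\Lambda)$. The equation $\Pi=0$ becomes $\Lambda^2=1+|q-\Lambda p|^2$, which on the solution reads
\[
\Lambda^2=3+\tfrac23\xi^2 .
\]
Hence the rays $\xi=\mp3$ are characteristics that end at the singular point. Along them the equation of variations is $d(\delta x)/d\tau=-\frac23\,\delta x/s$. So the distance to an infinitely close characteristic tends to zero like $s^{2/3}$.
\end{example}

\begin{example}
We construct an analytic three-component system with the constant speeds $-1,0,1$ and a gradient catastrophe. Write $u=(w,\rho)\in\C\times\R$, and on the surface
\[
\Sigma=\{\nu=0\},\qquad \nu=\rho+\sin\log|w|,\quad w\ne0,
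\]
prescribe the flux $f=(-iw,\ \cos\log|w|)$. On $\mathcal H$ put $\zeta=-t+ix=|\zeta|e^{i\varphi}$, $|\varphi|\le\pi/2$, and
\[
u=\bigl(\zeta^{\,i},\ x/|\zeta|\bigr).
\]
Since $\log|w|=-\varphi$, this function takes values in a compact part of $\Sigma$, and $f(u)=(-i\zeta^{\,i},-t/|\zeta|)$. Direct differentiation gives $u_t+f(u)_x=0$ and $|w_x(0,t)|=1/|t|$. By Lemma \ref{lm-2}, it remains to extend $f$ to a neighbourhood of $\Sigma$ so that
\begin{equation}\label{CK}
\det(\lambda-Df)=\lambda^3-\lambda .
\end{equation}

Write $Df=A+y\otimes d\nu$, where $y=\p f/\p\rho$ and $A$ involves only derivatives of $f$ along the level sets of $\nu$. Then
\[
\det(\lambda-Df)=\det(\lambda-A)-d\nu\bigl(\operatorname{adj}(\lambda-A)\,y\bigr).
\]
So \eqref{CK} is a linear system for $y$. It is uniquely solvable if the covectors $d\nu$, $d\nu\,A$, $d\nu\,A^2$ are independent, that is, if $\ker d\nu$ contains no nonzero $A$-invariant subspace.

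On $\Sigma$ this condition holds. There is no invariant line, because $A$ multiplies the $w$-component of a tangent vector by $-i$. The tangent plane is not invariant either. Indeed, on the tangent vectors with $w$-components $w$ and $iw$, the covector $d\nu\,A$ takes the values $-\sin\log|w|$ and $\cos\log|w|$, which do not both vanish.

Thus \eqref{CK} expresses $\p f/\p\rho$ analytically through the tangential derivatives. The Cauchy--Kovalevskaya theorem gives local extensions of $f$, and by uniqueness they glue to an extension near $\Sigma$.
\end{example}

\section{Conclusion}\label{sec-5}
Linear degeneracy does not by itself prevent the gradient catastrophe. For semisimple bihamiltonian systems the decisive extra property is the existence of Riemann invariants. Neither a strictly convex entropy, nor one Hamiltonian structure, nor smallness of the amplitude can take its place.

Several questions are not settled here. The metric in Theorem \ref{th-2} is indefinite, and we do not know whether the conjecture holds for Hamiltonian systems with a definite metric. The flux in Theorem \ref{th-3} is not analytic, and we do not claim that it has a convex entropy. It would be interesting to combine small amplitude with these two properties, and to find out whether a convex entropy suffices when $n=3$ or $4$. Finally, we have not studied the stability of the solution \eqref{sol}, so it remains to be decided whether the catastrophe occurs for an open set of initial data.

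\end{document}
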